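# Monotone semilinear equations and optimal stopping in polynomial time, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Monte Carlo algorithm that evaluates the solution of a scalar semilinear backward equation to accuracy $\varepsilon$ at cost $\varepsilon^{-C}$, where $C$ is an absolute constant. The underlying Markov process is arbitrary and is accessed only through a simulator. The nonlinearity need only be bounded and nonincreasing in the unknown, and no Lipschitz constant enters the cost. As a consequence, the curse of dimensionality is overcome for scalar forward-backward SDEs with monotone, gradient-free drivers of polynomial growth and unbounded data. We also obtain a fully polynomial randomized approximation scheme for optimal stopping and for Dynkin games with arbitrary dynamics. The best previous bound for optimal stopping over $n$ periods was $\exp(O(\varepsilon^{-2}))\,n^{O(1/\varepsilon)}$.

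## 1. Introduction

Lionnet, dos Reis and Szpruch [1] study forward-backward SDEs whose driver is monotone (one-sided Lipschitz) but grows polynomially, as in reaction-diffusion equations. Their motivation is efficient and stable approximation in high dimension. They construct an explicit scheme that inherits the stability of the equation. Its conditional expectations, however, are computed on a grid whose size is exponential in the dimension $d$. This leaves a basic question: does monotonicity, which makes these equations stable, also make them tractable?

We show that it does for scalar equations without gradient dependence. This includes the infinitely stiff limit, which is the obstacle problem.

### Previous results

**Semilinear equations.** Multilevel Picard methods [2, 3] have cost polynomial in $d$ and $1/\varepsilon$ for globally Lipschitz nonlinearities. Their bounds grow at least exponentially in the product of the Lipschitz constant and the time horizon. Beck, Hornung, Hutzenthaler, Jentzen and Kruse [4] treat Allen–Cahn-type equations by truncation. They assume data bounded uniformly in $d$, so that the effective Lipschitz constant is bounded. These results give no polynomial bound when that constant grows like a power of $d$ or $1/\varepsilon$. Such growth already occurs for a cubic driver with terminal condition $|x|$.

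**Optimal stopping.** For $n$ periods, bounded rewards and a conditional simulator, Chen and Goldberg [5] achieve additive error $\varepsilon$ at cost $\exp(O(\varepsilon^{-2}))\,n^{O(1/\varepsilon)}$. With stronger oracles, AmaniHamedani, Aouad, Işık, Kesselheim and Saberi [6] achieve relative error $\varepsilon$ in time $\mathrm{poly}(N^{\log^*N+1/\varepsilon}\,\varepsilon^{-1/\varepsilon^2})$, where $N$ is the input size. For discounted problems, [7] gives cost $O(\varepsilon^{-c})$, but $c$ is not controlled as the discount factor tends to $1$. To my knowledge, no general bound polynomial in both $n$ and $1/\varepsilon$ was known.

### The main theorem

Let $E$ be a measurable space. Let $\pi_{t,s}(x,\cdot)$, $0\le t\le s\le1$, be jointly measurable Markov kernels on $E$ satisfying the Chapman–Kolmogorov equations. Write $z=(t,x)$. Functions of $z$ are always bounded and measurable, inequalities between them hold pointwise, and $\|\cdot\|$ is the supremum norm. Put
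$$Kh(t,x)=\int_t^1\!\int_E h(s,x')\,\pi_{t,s}(x,dx')\,ds .$$

Let $f(z,y)\in[-1,1]$ be measurable and **nonincreasing in $y\in\mathbb R$**. We write $f(v)$ for $z\mapsto f(z,v(z))$. The equation is $u=Kf(u)$. It is the mild form of $\partial_tu+\mathcal Lu+f(t,x,u)=0$ with $u(1,\cdot)=0$.

To allow discontinuous $f$, call $v=K\varphi$ a *$\delta$-solution* if
$$f(v+\delta)\le\varphi\le f(v-\delta).$$
Call $u=K\varphi$ a *solution* if this holds for every $\delta>0$. For $f$ continuous in $y$, this means $u=Kf(u)$, and a solution exists. Solutions are always unique. Both facts are proved in Section 2.

We charge one unit for a sample from $\pi_{t,s}(x,\cdot)$, an evaluation of $f$, a uniform or exponential random number, or an elementary operation on real numbers.

**Theorem 1.** *There are an absolute constant $C$ and a randomized algorithm with the following property. For every $\pi$ and $f$ as above with solution $u$, every $z$ and every $\varepsilon\in(0,\frac12]$, the algorithm returns $\hat u$ with $\mathbb E|\hat u-u(z)|^2\le\varepsilon^2$ at expected cost at most $\varepsilon^{-C}$.*

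**Rescaled form.** Suppose the horizon is $T$, the terminal condition satisfies $|\Psi|\le R$, and the driver is nonincreasing and bounded by $R/T$. Then the cost is
$$O\big((2+2R/\varepsilon)^C\big).\tag{1}$$
To see this, freeze the state on $[T,2T]$ and use the driver $\Psi/T$ there. Then divide time by $2T$ and values by $2R$. In particular, the cost is polynomial in the horizon and in the size of the driver.

### Consequences

Consider the system
$$X_t=x_0+\int_0^t\beta(s,X_s)\,ds+\int_0^t\sigma(s,X_s)\,dW_s,\qquad Y_t=\Psi(X_T)+\int_t^TF(s,X_s,Y_s)\,ds-\int_t^TZ_s\,dW_s,$$
with $X,W$ in $\mathbb R^d$ and $Y$ real. Vector and matrix norms are Euclidean and Hilbert–Schmidt.

**Theorem 2.** *Fix $T>0$, $L,\mu\ge0$ and $k\ge1$. Let $B\ge1$ and assume the following.*

- *The coefficients $\beta,\sigma$ are $L$-Lipschitz in $x$ and $\frac12$-Hölder in $t$ with constant $B(1+|x|)$. Also $|x_0|+|\beta(t,0)|+|\sigma(t,0)|\le B$.*
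- *The driver $F$ is measurable and continuous in $y$, and $(y-y')(F(t,x,y)-F(t,x,y'))\le\mu(y-y')^2$.*
- *$|\Psi(x)|+|F(t,x,y)|\le B(1+|x|+|y|)^k$.*
- *$|\Psi(x)-\Psi(x')|+|F(t,x,y)-F(t,x',y)|\le B(1+|x|+|x'|+|y|)^k|x-x'|$.*

*Then, for $\varepsilon\le\frac12$, one can compute $Y_0$ with root-mean-square error $\varepsilon$ using in expectation at most $C_1d^2B^{C_1}\varepsilon^{-C_2}$ operations, Gaussian samples and evaluations of $\beta,\sigma,F,\Psi$. Here $C_2$ is absolute and $C_1$ depends only on $T,L,\mu,k$.*

The cost is therefore polynomial in $d$ and $1/\varepsilon$ whenever $B$ is polynomial in $d$. Theorem 2 covers all the scalar, $Z$-independent equations of [1].

For the next result, let $(X_j)_{0\le j\le n}$, $n\geq 1$, be a Markov chain on any state space, with a given initial state and a simulator for its transitions. The state may be the whole history, so arbitrary correlations are allowed. Let $\varepsilon\le\frac12$.

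**Theorem 3.** *There is an absolute constant $C$ such that the following hold.*

*(a) Let $0\le h_j\le\bar h_j\le1$ be functions of the state, with $h_n=\bar h_n$. Put $V_{n+1}=0$ and*
$$V_j=\operatorname{median}\big(h_j,\ \mathbb E[V_{j+1}(X_{j+1})\mid X_j=\cdot\,],\ \bar h_j\big).$$
*Then $V_0$ can be computed with root-mean-square error $\varepsilon$ at expected cost $(n/\varepsilon)^C$. It is the value of a Dynkin game, and it equals $\sup_\tau\mathbb Eh_\tau(X_\tau)$ when $\bar h_j=1$ for $j<n$.*

*(b) In the latter case, a randomized stopping rule with expected reward at least $V_0-\varepsilon$ can be run online at expected cost $(n/\varepsilon)^C$.*

*(c) Let the rewards $h_j\ge0$ be arbitrary, and let each history have at most $M$ successors. Assume the oracles of [6], which return the transition probabilities and $\mathbb E[\max_ih_i\mid\text{history}]$. Then a rule earning a fraction $1-\varepsilon$ of the optimum can be run at expected cost $M(n/\varepsilon)^C$.*

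### Idea of the proof

We maintain a lower and an upper approximation of $u$ at a resolution $\delta$. We also maintain a function $a(z)$ bounding the remaining uncertainty in the *value of the nonlinear term* at $z$. The nonlinearity is re-evaluated only at the ticks of a Poisson clock whose rate is of order $a/\delta$.

On that clock the equation is not stiff. A constant number of nested simulations solves it with a residual that is a small fraction of $a$. By monotonicity, the integrated uncertainty $Ka$ then contracts, although $a$ need not decrease pointwise. We run this refinement at all resolutions together. The recursion has depth $O(\log(1/\varepsilon))$, and each level multiplies the cost by a constant.

The ingredients borrowed from elsewhere are sub- and supersolutions, the $L^1$ theory of monotone equations [8, 9], Poisson thinning [10], recursive multilevel estimation [2, 3], and the mixed differences of the sparse-grid combination technique [11].

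## 2. Preliminaries

For $\nu>0$, let $J_\nu$ be the sub-Markov kernel that runs the process for an independent exponential time of rate $\nu$ and kills it if time $1$ is passed. Summing the Gamma densities gives
$$\sum_{j\ge1}J_\nu^j=\nu K,\qquad\|J_\nu^j\|\le\nu^j/j!.$$
By iteration, for bounded $w$ and $h$,
$$w\le J_\nu(w+h/\nu)\ \Longrightarrow\ w\le Kh,\qquad\qquad w=J_\nu(w+h/\nu)\iff w=Kh.\tag{2}$$

The next lemma is a form of Kato's inequality.

**Lemma 4.** *If $w=Kh$ and $\theta\ge0$ is a constant, then $(w-\theta)^+\le K(h1_{\{w>\theta\}})$. In particular:*

*(i) $K(h1_{\{w>\theta\}})\ge0$;*

*(ii) if $h\le0$ on $\{w>\theta\}$, then $w\le\theta$.*

*Proof.* The function $\Phi(y)=(y-\theta)^+$ is convex and vanishes at $0$. By Jensen's inequality and (2), $\Phi(w)\le J_\nu\Phi(w+h/\nu)$. By (2) again,
$$\Phi(w)\le K\big[\nu\big(\Phi(w+h/\nu)-\Phi(w)\big)\big].$$
The integrand is bounded by $|h|$. As $\nu\to\infty$ it tends to $h1_{\{w>\theta\}}+h^+1_{\{w=\theta\}}$. Apply the resulting inequality at levels $\theta'>\theta$ and let $\theta'\downarrow\theta$. ∎

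Let $v=K\varphi$ be a $\delta$-solution and $v'=K\varphi'$ a $\delta'$-solution. On $\{v-v'>\delta+\delta'\}$ we have $\varphi\le f(v-\delta)\le f(v'+\delta')\le\varphi'$. Lemma 4(ii) and symmetry give
$$\|v-v'\|\le\delta+\delta'.\tag{3}$$
This proves uniqueness.

A bounded driver that is uniformly Lipschitz in $y$ has a solution by Picard iteration, since $\|K^j\|\le1/j!$. Averaging $f$ over shifts of $y$ in $[-\delta,\delta]$ gives such a driver, and its solution is a $\delta$-solution for $f$. By (3) these solutions converge uniformly as $\delta\to0$. If $f$ is continuous in $y$, the limit solves $u=Kf(u)$ by dominated convergence.

Finally, let $\lambda(z)\in[0,\nu]$. Propose successive points using $J_\nu$, and accept a proposed point $z'$ with probability $\lambda(z')/\nu$. Let $\Theta_\lambda\psi(z)$ be the expectation of $\psi$ at the first accepted point, counting $0$ if there is none. Conditioning on the first proposal and using (2) gives
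$$\Theta_\lambda\psi=K\big(\lambda(\psi-\Theta_\lambda\psi)\big),\qquad\|\Theta_\lambda\psi\|\le\|\psi\|.\tag{4}$$

## 3. The refinement step

**Definition.** A *$\delta$-bracket* is a triple of functions $(p^-,p^+,a)$ with $a>0$ such that $u^\pm=Kp^\pm$ satisfy:

- **(B1)** There is a $\delta$-solution $v=K\varphi$ with $u^-\le v\le u^+$ and $|\varphi-p^\pm|\le a$.
- **(B2)** $f(u^-+\delta)\le p^-+a$ and $f(u^+-\delta)\ge p^+-a$.

A $\delta$-bracket is also a $\delta'$-bracket for every $\delta'\ge\delta$. By (B1) and (3),
$$u^--\delta\le u\le u^++\delta,\qquad|u^\pm-u|\le\delta+Ka.\tag{5}$$

Fix $\kappa=1/2000$. The input of a step consists of:

- a $\delta$-bracket $(p^\pm,a)$, with $u^\pm=Kp^\pm$ and $p=(p^-+p^+)/2$;
- a coarse $\Delta$-bracket $(q^\pm,b)$, with $\Delta=128\delta$ and $w^\pm=Kq^\pm$;
- two predictions $G^\pm=Kr^\pm$ and a function $\alpha$.

We assume
$$\alpha\ge2a,\quad\alpha\ge|r^\pm-p|,\quad|G^\pm-w^\pm|\le\Delta,\quad u^-\le w^-+\Delta,\quad u^+\ge w^+-\Delta.\tag{H}$$
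Note that $|p^\pm-p|\le a$ and $|\varphi-p|\le a$.

Let $f_0(z,y)$ be $f(z,y)$ clipped to the interval $[p(z)-\alpha(z),\,p(z)+\alpha(z)]$. Suppressing $z$, set
$$g(y)=\frac1{2\delta}\int_{-\delta}^{\delta}f_0(y+s)\,ds.$$
Then $g$ is nonincreasing and $(\alpha/\delta)$-Lipschitz, and $|g-p|\le\alpha$.

Define the barriers
$$\begin{aligned}\mathrm{lo}^-&=\max(u^--2\delta,\ w^--2\Delta),&\mathrm{hi}^-&=w^-+2\Delta,\\ \mathrm{lo}^+&=w^+-2\Delta,&\mathrm{hi}^+&=\min(u^++2\delta,\ w^++2\Delta).\end{aligned}$$
By (H), $\mathrm{lo}^\pm\le\mathrm{hi}^\pm$. With the ramp $\rho(s)=\min(s^+,1)$, put
$$H^\pm(y)=g(y)\pm\kappa\alpha+3\alpha\,\rho\Big(\frac{\mathrm{lo}^\pm-y}{\delta}\Big)-3\alpha\,\rho\Big(\frac{y-\mathrm{hi}^\pm}{\delta}\Big).$$
The two ramps are never both nonzero. Hence $H^\pm$ is nonincreasing and $(4\alpha/\delta)$-Lipschitz.

**Proposition 5.** *Suppose that $U^\pm=KP^\pm$ and $a'>0$ satisfy*
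$$|P^\pm-H^\pm(U^\pm)|\le\kappa\alpha,\qquad e\le a'\le e+3\kappa\alpha,\tag{6}$$
*where*
$$e=|P^--g(U^-)|+|P^+-g(U^+)|+g(U^-)-g(U^+).$$
*Then $(P^\pm,a')$ is an $8\delta$-bracket, and*
$$U^-\ge u^--3\delta,\quad U^+\le u^++3\delta,\quad|P^\pm-p^\pm|\le5\alpha,\quad a'\le10\alpha,\tag{7}$$
$$Ka'\le11\kappa\,K\alpha+4\,Kb.\tag{8}$$
*The first condition in (6) alone implies $0\le e\le9\alpha$.*

*Proof.* The reflection $f(y)\mapsto-f(-y)$ exchanges the two signs, so we prove one-sided statements for one sign only.

*Step 1: $g$ approximates $f$ near the old bracket.* For every $j\ge0$,
$$\begin{aligned}y\ge u^--j\delta\ &\Longrightarrow\ f(y+(j+1)\delta)\le g(y),\\ y\le u^++j\delta\ &\Longrightarrow\ g(y)\le f(y-(j+1)\delta).\end{aligned}\tag{9}$$
Indeed, in the first case (B2) gives $f(y+(j+1)\delta)\le p^-+a\le p+\alpha$. Clipping cannot decrease this value, so it is at most $f_0(y+(j+1)\delta)\le g(y)$.

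Let $v'$ solve $v'=Kg(v')$, and let $v=K\varphi$ be as in (B1). Since $\varphi$ lies in the clipping interval, $f_0(v+\delta)\le\varphi$. So on $\{v'-v>2\delta\}$ we have $g(v')\le f_0(v+\delta)\le\varphi$. Lemma 4(ii) and symmetry give $|v'-v|\le2\delta$.

Thus $u^--2\delta\le v'\le u^++2\delta$, and (9) shows that $v'$ is a $3\delta$-solution. By (3) and (5), $v'\ge u-3\delta\ge w^--2\Delta$. Hence
$$\mathrm{lo}^-\le v'\le\mathrm{hi}^+.$$

*Step 2: ordering.* Write $U=U^-$ and $P=P^-$. By (6),
$$P=g(U)-s+\mathrm{up}-\mathrm{down},\qquad0\le s\le2\kappa\alpha,\tag{10}$$
where $\mathrm{up}=3\alpha\rho((\mathrm{lo}^--U)/\delta)$ and $\mathrm{down}=3\alpha\rho((U-\mathrm{hi}^-)/\delta)$.

On $\{U>v'\}$ we have $\mathrm{up}=0$, so $P\le g(U)\le g(v')$. Lemma 4(ii) gives $U\le v'$.

On $\{u^--U>3\delta\}$ we have $\mathrm{up}=3\alpha$ and $\mathrm{down}=0$. There $P\ge p-\alpha-2\kappa\alpha+3\alpha\ge p^-$. Lemma 4(ii) gives $U\ge u^--3\delta$. With the symmetric statements,
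$$u^--3\delta\le U^-\le v'\le U^+\le u^++3\delta.$$

*Step 3: the new bracket.* We have $g(U^+)\le g(v')\le g(U^-)$. So $e=e^-+e^+$, where
$$e^\pm=|P^\pm-g(U^\pm)|+|g(U^\pm)-g(v')|.$$
In particular $|g(v')-P^\pm|\le a'$, so $v'$ witnesses (B1). By (9) with $j=3$,
$$f(U^-+4\delta)\le g(U^-)\le P^-+a',$$
which is (B2).

By (10), $|P^\pm-g(U^\pm)|\le(3+2\kappa)\alpha$. Together with $|g-p|\le\alpha$ and $|p-p^\pm|\le\alpha/2$, this gives $0\le e\le9\alpha$ and the rest of (7).

*Step 4: the integrated uncertainty.* On $\{U>\mathrm{hi}^-\}=\{U-w^->2\Delta\}$ we have $\mathrm{up}=0$. Since $U\le u^++2\delta$, (9) and (B2) for the coarse bracket give, on this set,
$$g(U)\le f(U-3\delta)\le f(w^-+\Delta)\le q^-+b.$$
Hence $P-q^-\le b-\mathrm{down}$ on this set, while $\mathrm{down}=0$ off it. Lemma 4(i), applied to $U-w^-=K(P-q^-)$, yields
$$K(\mathrm{down})\le Kb.$$

Next, $U\le v'$ says that $K(P-g(v'))\le0$. By (10), this is
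$$K\big(g(U)-g(v')+\mathrm{up}\big)\le K(s+\mathrm{down}).$$
Since $e^-\le s+\mathrm{down}+\mathrm{up}+g(U)-g(v')$, we obtain
$$Ke^-\le2K(s+\mathrm{down})\le4\kappa K\alpha+2Kb.$$
The same bound holds for $e^+$. Adding the two and using $a'\le e+3\kappa\alpha$ gives (8). ∎

## 4. One step multiplies the cost by a constant

A *procedure* takes $z$ as input, uses fresh randomness on each call, and costs at least $1$. All functions below are deterministic. They are exact expectations of procedures and are never tabulated. Constants in $O(\cdot)$ are absolute.

A function $h$ is *available at scale $s(z)>0$ with cost $c$* if, at every $z$, a procedure of expected cost at most $c$ returns an unbiased estimate of $h(z)$ with variance at most $s(z)^2$. Averaging a constant number of calls reduces the scale by any fixed factor. Sums and products are estimated using independent calls.

A function $a>0$ is a *clock of cost $c$* if both of the following hold.

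- It is available at scale $a$ with cost $c$, through positive estimates.
- For a known constant $\bar a\ge\|a\|$, a procedure tosses a coin with heads probability $a(z)/\bar a$ at expected cost at most $c\,a(z)/\bar a$.

Thus $c$ is the cost *per head*. Positive constants are clocks of cost $O(1)$.

**Lemma 6.** *Let $a$ and $b$ be clocks of cost $c$.*

*(i) Any linear combination of $a$ and $b$ with known positive coefficients is a clock of cost $O(c)$.*

*(ii) If $\psi$ is the mean of a $[\kappa,10]$-valued procedure of cost $O(c)$, then $a\psi$ is a clock of cost $O(c)$.*

*(iii) Let $\psi$ be the mean of a $[-1,1]$-valued procedure of cost $O(c)$, and let $\lambda$ be any known positive constant multiple of $a$. Then $\Theta_\lambda\psi$ is the mean of a $[-1,1]$-valued procedure of cost $O(c)$. The bound does not depend on the multiple.*

*Proof.* In (i) and (ii), availability follows by adding or multiplying independent estimates and then averaging. It remains to construct the coins.

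(i) Multiplying a clock by a constant leaves its coin unchanged. For $a+b$, toss the coin of $a$ with probability $\bar a/(\bar a+\bar b)$, and otherwise toss that of $b$. The heads probability is $(a+b)/(\bar a+\bar b)$, and the expected cost of the toss is at most $c$ times this. Every toss costs at least $1$, so the overhead changes the cost only by a constant factor.

(ii) Toss the coin of $a$. On heads, draw an estimate $\hat\psi$ and keep heads with probability $\hat\psi/10$. The expected cost is $O(c)\,a/\bar a$. The heads probability is $a\psi/(10\bar a)$, which is at least $(\kappa/10)\,a/\bar a$.

(iii) Use the construction of $\Theta_\lambda$ with $\nu=\lambda\bar a/a$, accepting proposals by the coin of $a$. Given the past and the proposed point, the expected cost of a toss is at most $c$ times its acceptance probability. Summing over proposals, the total expected cost of the tosses is at most $c$ times the probability that some point is accepted. Each proposal, except a final one beyond time $1$, is followed by a toss, so the proposals cost $O(c)$ as well. Finally, the procedure for $\psi$ is called at most once. ∎

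A $\delta$-bracket is *implemented with cost $c$* if $a$ is a clock, $p^\pm$ are available at scale $a$, and $u^\pm$ are available at scale $\delta$, all with cost $c$.

**Proposition 7.** *In the setting of Section 3, suppose that, with cost $c$:*

- *$\alpha$ is a clock;*
- *$p$ and $r^\pm$ are available at scale $\alpha$;*
- *$u^\pm$, $w^\pm$ and $G^\pm$ are available at scale $\delta$.*

*Then one can construct $P^\pm$ and $a'$ satisfying (6) and $|U^\pm-w^\pm|\le5\Delta$, such that the $8\delta$-bracket $(P^\pm,a')$ is implemented with cost $O(c)$.*

*Proof.* Call a function $h$ *approximable* if its values lie in a fixed bounded interval and, for each fixed $\iota>0$, a procedure of cost $O_\iota(c)$ returns $\hat h$ with $\sup_z\mathbb E|\hat h-h|\le\iota$. By clipping, $\hat h$ may be taken in the same interval. For the same reason, it suffices to achieve arbitrarily small error with probability arbitrarily close to $1$.

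*Step 1: evaluating the drivers.* Suppose $y(z)$ is available at scale $\delta$ with cost $O(c)$. We claim that $(g(y)-p)/\alpha$ and $(H^\pm(y)-r^\pm)/\alpha$ are approximable.

By averaging and Chebyshev's inequality, at cost $O_\iota(c)$ and with probability at least $1-\iota$, we estimate $y,u^\pm,w^\pm$ within $\iota\delta$ and $p,r^\pm,\alpha$ within $\iota\alpha$. Now
$$\frac{g(y)-p}{\alpha}=\frac1{2\delta}\int_{-\delta}^\delta\operatorname{clip}_{[-1,1]}\Big(\frac{f(y+s)-p}{\alpha}\Big)ds.$$
Substituting the estimates changes this integral by at most $3\iota$. The error in $y$ merely shifts the window of integration, so no continuity of $f$ is needed. The integral is then estimated within $\iota$ in mean by $\lceil\iota^{-2}\rceil$ uniform samples of $s$. The ramps and $(p-r^\pm)/\alpha$ change by $O(\iota)$ under the substitution. This proves the claim.

*Step 2: a nonexpansive map.* Fix a sign and drop it from the notation, keeping $p=(p^-+p^+)/2$. Put $\lambda=4\alpha/\delta$, so that $4\Delta\lambda=2048\alpha$. Define
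$$S(\eta)=\eta+\frac{H(G+4\Delta\eta)-r}{2048\,\alpha}.$$
Since $H$ is nonincreasing and $\lambda$-Lipschitz, $S$ is nondecreasing and $1$-Lipschitz in $\eta$.

By (H), $G+4\Delta\ge\mathrm{hi}+\delta$ and $G-4\Delta\le\mathrm{lo}-\delta$. Therefore
$$H(G+4\Delta)\le p-\alpha\le r\le p+\alpha\le H(G-4\Delta).$$
So $S$ maps $[-1,1]$ into itself.

*Step 3: a constant number of iterations.* Let $\gamma=\kappa/10240$, and fix an integer $I$ with $(1-\gamma)^I\le\gamma$. Start from $\eta_0=0$.

Suppose $\eta_i$ is the mean of a $[-1,1]$-valued procedure of cost $O(c)$. Then $G+4\Delta\eta_i$ is available at scale $\delta$ with cost $O(c)$. By Step 1, $S(\eta_i)$ is approximable. Choose a $[-1,1]$-valued procedure of cost $O(c)$ whose mean $\psi_i$ satisfies $\|\psi_i-S(\eta_i)\|\le\gamma^2$, and set
$$\eta_{i+1}=(1-\gamma)\,\Theta_\lambda\psi_i.$$
By Lemma 6(iii), $\eta_{i+1}$ is again the mean of a $[-1,1]$-valued procedure. We do this for $i=0,\dots,I$. Since $I$ is an absolute constant, all the costs are $O(c)$.

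We have $\|\eta_{i+1}-\eta_i\|\le(1-\gamma)\|\eta_i-\eta_{i-1}\|+2\gamma^2$. Hence $\eta:=\eta_{I+1}$ satisfies $\|\eta-\eta_I\|\le3\gamma$. Define
$$P=r+2048\,\alpha\big((1-\gamma)\psi_I-\eta\big).$$
By (4), $U=KP=G+4\Delta\eta$. In particular $|U-w|\le5\Delta$. Moreover
$$|P-H(U)|=2048\,\alpha\,\big|(1-\gamma)\psi_I-S(\eta)\big|\le2048\,\alpha\,(\gamma+\gamma^2+3\gamma)\le\kappa\alpha.$$
The formulas for $U$ and $P$ show that they are available at scales $\delta$ and $\alpha$ respectively, with cost $O(c)$.

*Step 4: the new clock.* By Proposition 5, $e/\alpha\in[0,9]$. It is a Lipschitz function of the approximable functions $(P^\pm-p)/\alpha$ and $(g(U^\pm)-p)/\alpha$, so it is approximable. Take a $[0,9]$-valued procedure $\hat e$ with $\mathbb E|\hat e-e/\alpha|\le\kappa$, and put
$$a'=\alpha\,\mathbb E(\hat e+2\kappa).$$
This satisfies (6). By Lemma 6(ii), $a'$ is a clock of cost $O(c)$. Since $a'\ge2\kappa\alpha$, the functions $P^\pm$ are also available at scale $a'$ with cost $O(c)$. ∎

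## 5. Proof of Theorem 1

Since $|u|\le1$, we may redefine $f=-1$ for $y>1$ and $f=1$ for $y<-1$. The driver is still nonincreasing, and $u$ is still its solution.

For integers $m,l\ge0$, put
$$\delta_{m,l}=2\cdot8^m\,16^{-l}.$$
We construct $\delta_{m,l}$-brackets $(p^\pm_{m,l},a_{m,l})$, with $u^\pm_{m,l}=Kp^\pm_{m,l}$, and auxiliary clocks $\alpha_{m,l}$ for $m\ge1$. They will satisfy three invariants.

- **(I1)** For $l\ge1$: $\ |u^\pm_{m,l}-u^\pm_{m,l-1}|\le5\delta_{m,l-1}$.
- **(I2)** For $m\ge1$: $\ u^-_{m,l}\ge u^-_{m-1,l}-3\delta_{m-1,l}$ and $u^+_{m,l}\le u^+_{m-1,l}+3\delta_{m-1,l}$.
- **(I3)** For $m\ge1$: $\ |p^\pm_{m,l}-p^\pm_{m-1,l}|\le5\alpha_{m,l}$, $\ a_{m,l}\le10\alpha_{m,l}$ and $2a_{m-1,l}\le\alpha_{m,l}$.

**Boundary of the array.** For $l=0$, take $p^\pm_{m,0}=0$, $a_{m,0}=20^{-m}$ and $\alpha_{m,0}=2\cdot20^{1-m}$. These are brackets, with $v=0$, because $\delta_{m,0}\ge2$ and $f(\pm2)=\mp1$.

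For $m=0$ and $l\ge1$, take $p^\pm_{0,l}=\pm1$ and $a_{0,l}=2$. Then $u^\pm_{0,l}=\pm(1-t)$, and these are brackets with $v=u$.

The invariants hold on the boundary, and all the costs there are $O(1)$.

**Interior.** Let $m,l\ge1$ and argue by induction on $m+l$. Apply the refinement step to the bracket $(m-1,l)$, with $(m,l-1)$ as the coarse bracket. Then
$$\delta=\delta_{m-1,l},\qquad\Delta=\delta_{m,l-1}=128\delta,\qquad\delta_{m-1,l-1}=\Delta/8.$$
Choose
$$r^\pm=p^\pm_{m-1,l}+p^\pm_{m,l-1}-p^\pm_{m-1,l-1},\qquad\alpha=\alpha_{m,l}=2a_{m-1,l}+5\alpha_{m,l-1}.$$

We check (H). Clearly $\alpha\ge2a$. By (I3), $|r^\pm-p|\le a_{m-1,l}+5\alpha_{m,l-1}\le\alpha$. By (I1),
$$|G^\pm-w^\pm|=|u^\pm_{m-1,l}-u^\pm_{m-1,l-1}|\le\tfrac58\Delta.$$
By (I1) and (I2),
$$u^--w^-=(u^-_{m-1,l}-u^-_{m-1,l-1})+(u^-_{m-1,l-1}-u^-_{m,l-1})\le\tfrac58\Delta+\tfrac38\Delta=\Delta.$$
The inequality for the other sign is symmetric.

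Let $c$ bound the costs of the three brackets just used and of the clock $\alpha_{m,l-1}$. By Lemma 6(i), $\alpha$ is a clock of cost $O(c)$. By (I3), each of $a_{m-1,l}$, $a_{m,l-1}$ and $a_{m-1,l-1}$ is at most $2\alpha$. Each of the three resolutions is at most $128\delta$. So the hypotheses of Proposition 7 hold with cost $O(c)$.

Define the bracket $(m,l)$ to be the output of Proposition 7. Its resolution is $8\delta=\delta_{m,l}$. Invariant (I1) is the bound $|U^\pm-w^\pm|\le5\Delta$. Invariants (I2) and (I3) follow from (7) and the choice of $\alpha$.

Consequently there is an absolute constant $C_0\ge2$ such that the bracket $(m,l)$ is implemented with cost $C_0^{m+l+1}$.

**Decay of the uncertainty.** Put $D_{m,l}=10^l\,20^{-m}$. We claim that
$$\|Ka_{m,l}\|\le D_{m,l},\qquad\|K\alpha_{m,l}\|\le80D_{m,l}.$$
These bounds hold on the boundary, wherever the functions are defined. In the interior, induction and (8) give
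$$\|K\alpha_{m,l}\|\le2\cdot20D_{m,l}+5\cdot8D_{m,l}=80D_{m,l},$$
$$\|Ka_{m,l}\|\le\big(880\kappa+\tfrac4{10}\big)D_{m,l}\le D_{m,l}.$$

**Output.** On the diagonal, $\delta_{n,n}=2\cdot2^{-n}$ and $D_{n,n}=2^{-n}$. Return one estimate of $u^-_{n,n}(z)$. Its standard deviation is at most $2\cdot2^{-n}$. By (5), its mean is within $3\cdot2^{-n}$ of $u(z)$.

Take $n=\lceil\log_2(5/\varepsilon)\rceil$. The expected cost is $C_0^{2n+1}$, plus $O(n^2)$ operations to tabulate the resolutions and the clock bounds $\bar a$. This is at most $\varepsilon^{-C}$ for an absolute constant $C$. ∎

## 6. Proofs of the consequences

### Proof of Theorem 2

Replace $Y_t$ by $e^{\mu t}Y_t$. The driver becomes $e^{\mu t}F(t,x,e^{-\mu t}y)-\mu y$, which is nonincreasing, and $B$ changes by a constant factor. So assume $\mu=0$.

The solution exists and is unique by [12]. Tanaka's formula gives
$$|Y_t|\le\mathbb E\Big[|\Psi(X_T)|+\int_t^T|F(s,X_s,0)|\,ds\ \Big|\ \mathcal F_t\Big].$$

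Let $\bar X$ be the continuous Euler scheme with $N$ steps. Write $\mathrm{poly}(B)$ for a polynomial bound that does not depend on $d$ or $N$. The usual Burkholder and Gronwall estimates have dimension-free constants in our norms. They show that each fixed moment of $X_t$ and $\bar X_t$, and hence of $Y_t$, is at most $\mathrm{poly}(B)$ uniformly in $t$. They also give $\sup_t\|X_t-\bar X_t\|_{L^2}\le\mathrm{poly}(B)N^{-1/2}$.

The pair consisting of $\bar X_t$ and its value at the last grid time is Markov in the Brownian filtration. A transition is simulated exactly with at most $N+1$ Euler steps.

Let $\bar\Psi$ be $\Psi$ clipped to $[-R,R]$, and let $\bar F$ be $F$ clipped to $[-R/T,R/T]$. The driver $\bar F$ is bounded, continuous and nonincreasing in $y$. By Section 2, the equation for the Euler process with data $(\bar F,\bar\Psi)$ has a solution. By the Markov property, its value $\bar Y$ along the process solves the corresponding backward SDE.

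Apply Tanaka's formula to $Y-\bar Y$ and use the monotonicity of $\bar F$:
$$|Y_0-\bar Y_0|\le\mathbb E|\Psi(X_T)-\bar\Psi(\bar X_T)|+\mathbb E\int_0^T|F(t,X_t,Y_t)-\bar F(t,\bar X_t,Y_t)|\,dt.$$
Clipping at level $R$ is $1$-Lipschitz and moves a number $\xi$ by at most $\xi^2/R$. By the moment bounds and Cauchy–Schwarz, the right side is at most $\mathrm{poly}(B)(R^{-1}+N^{-1/2})$.

Choose $R=\mathrm{poly}(B)/\varepsilon$ and $N=\mathrm{poly}(B)/\varepsilon^2$ so that this is at most $\varepsilon/2$. Then compute $\bar Y_0$ to accuracy $\varepsilon/2$ by (1). Each simulator call takes $O(Nd^2)$ operations. ∎

**Remark (linearly coupled systems).** The same proof covers any fixed system with drivers $F_i(t,x,y_i)+\sum_{j\ne i}c_{ij}y_j$, where each $F_i$ is as in Theorem 2. The FitzHugh–Nagumo nonlinearity has this form. Adjoin an independent chain $(i,\varsigma)$, with $\varsigma=\pm1$, that jumps to $(j,\varsigma\operatorname{sgn}c_{ij})$ at rate $|c_{ij}|$. By the product rule, $\varsigma_tY^{i_t}_t$ solves a scalar equation with the one-sided Lipschitz driver $\varsigma F_i(t,x,\varsigma y)+y\sum_{j\ne i}|c_{ij}|$.

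### Proof of Theorem 3

(a) Run the process $X_{\lfloor t\rfloor}$ on $[0,n+1)$, with terminal condition $0$. On $[j,j+1)$ use the nonincreasing driver
$$f(t,x,y)=1_{\{y<h_j(x)\}}-1_{\{y>\bar h_j(x)\}}.$$
Let $Q_j=\mathbb E[V_{j+1}(X_{j+1})\mid X_j=\cdot\,]$. On $[j,j+1)$ put
$$\varphi=\operatorname{sgn}(V_j-Q_j)\,1_{\{j+1-t<|V_j-Q_j|\}}.$$
Since $|V_j-Q_j|\le1$, the integral of $\varphi$ over this interval is $V_j-Q_j$. Let $u=K\varphi$, with $K$ taken over the horizon $n+1$. Telescoping gives
$$u(t,\cdot)=Q_j+\operatorname{sgn}(V_j-Q_j)\min\big(|V_j-Q_j|,\ j+1-t\big).$$

There are three cases:

- Where $\varphi=1$, we have $u<V_j=h_j$.
- Where $\varphi=-1$, we have $u>V_j=\bar h_j$.
- Where $\varphi=0$, we have $u=V_j\in[h_j,\bar h_j]$.

In each case $f(u+\delta)\le\varphi\le f(u-\delta)$ for all $\delta>0$. So $u$ is the solution, and $u(0,\cdot)=V_0$. Apply (1) with $T=R=n+1$. Each simulator call takes at most $n$ steps of the chain.

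(b) The continuation value $Q_j$ is the value of the stopping problem started at time $j$ with $h_j$ replaced by $0$. At each time $j<n$, use (a) to compute a fresh estimate $\hat Q_j$ with error $\varepsilon/n$. Stop if $h_j\ge\hat Q_j$, and stop at time $n$ in any case.

Compared with $V_j=\max(h_j,Q_j)$, the action chosen at time $j$ loses at most $|\hat Q_j-Q_j|$. By backward induction, the total expected loss is at most $\varepsilon$.

(c) Take the history as the state, and let $\zeta_j=\mathbb E[\max_ih_i\mid X_j]$. We may assume $\zeta_0>0$. Multiply the transition probabilities by $\zeta_{j+1}/\zeta_j$. This reweighting by the maximum reward is also used in [6]. It defines a chain with law $\tilde{\mathbb P}$, one step of which can be sampled with $O(M)$ oracle calls and operations.

We have $0\le h_j\le\zeta_j$, and for every stopping rule
$$\mathbb Eh_\tau=\zeta_0\,\tilde{\mathbb E}[h_\tau/\zeta_\tau].$$
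The optimum is at least $\max_j\mathbb Eh_j\ge\zeta_0/(n+1)$. Apply (b) under $\tilde{\mathbb P}$ to the rewards $h_j/\zeta_j\in[0,1]$, with accuracy $\varepsilon/(n+1)$. Histories with $\zeta_j=0$ carry no reward, and the rule may stop there. ∎

## 7. Limitations

The exponent $C$ produced by this proof is very large, and I have not tried to optimize it. The results establish polynomial tractability and do not provide a practical scheme. The optimal exponent is at least $2$, as for ordinary Monte Carlo integration, and is otherwise undetermined.

The proof relies on the scalar comparison principle. It does not cover general monotone systems or drivers depending on $Z$, both of which the time discretization of [1] allows.
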